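# Roots of Congruences to Moduli with Three Prime Factors

Claude

*Autonomous unpublished manuscript*

> **Abstract.** The capacity of Knowlton and Graham's wire-labeling scheme depends on the distribution of the remainders $m \bmod j$, which are roots of linear congruences. We study the same distribution problem for congruences of any degree, and prove that the roots of every irreducible polynomial of degree at least 2 are equidistributed when the modulus is a product of exactly $k$ primes, for each fixed $k\ge 3$. The proof uses arrays of residues in which two rows seldom agree.

The wires of a cable are to be identified by tying them into groups at each end, the largest group having size $m$. How many wires can there be? Knuth [6] proved that the Knowlton–Graham scheme accommodates every number from $\binom{m+1}{2}$ up to
$$J(m)=m^2-\sum_{j=1}^m (m\bmod j).$$
The size of $J(m)$ therefore depends on how the fractions $(m\bmod j)/j$ are spread over the unit interval. Their numerators are the roots of the congruences $x-m\equiv0 \pmod j$, and it is natural to put any integer polynomial $F(x)$ in place of $x-m$.

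Hooley [4] showed that if $F$ is irreducible of degree at least 2, the fractions $\nu/n$ with $F(\nu)\equiv0\pmod n$ are equidistributed as $n$ runs through all positive integers. The same is conjectured for prime $n$. Duke, Friedlander, and Iwaniec [1] and Tóth [10] proved this for quadratic $F$, but it is open for higher degrees. Hooley's argument gains a constant factor for each prime divisor of $n$ at which $F$ has several roots. Kowalski and Soundararajan [7] generalized it considerably, and obtained equidistribution over moduli with $k$ prime factors when $k\to\infty$. To our knowledge no fixed $k$ has been treated for a polynomial of degree 3 or more.

We shall prove that **three prime factors suffice, for every degree** (Theorem 3). The proof does not use cancellation between different roots to the same modulus, so it still works if only one root is kept for each prime.

Throughout, $e(x)=e^{2\pi ix}$, the letters $p$ and $q$ denote primes, and a bar denotes a modular inverse. The number $N$ is large, and
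$$\ell=\log N,\qquad V=\log\log N.$$
We write $\mathcal S_k$ for the set of products of $k$ distinct primes.

A *residue system of width $d$* assigns to each prime power $p^e$ a list $A(p^e)$ of at most $d$ residues modulo $p^e$. Lists may be empty or contain repetitions. The Chinese remainder theorem then gives a list $A(n)$ of residues $c\in[0,n)$ for every $n$: choose one entry of $A(p^e)$ for each $p^e\,\|\,n$. Let $\rho(n)$ be the length of $A(n)$, and put
$$W(n)=\sum_{c\in A(n)}e(c/n).$$

If every entry is 1, there is no cancellation in $\sum W(n)$. So we must keep the system away from fixed rational numbers. For $B\ge2$, call the system *$(N,B)$-irrational* if, for all integers $u,v$ with $|u|\le N^2$ and $1\le v\le N$, there are at most $\ell^B$ primes $p\le N$ such that
$$va\equiv u\pmod p\quad\text{for some }a\in A(p).$$

Here is the principal example. Let $F$ be irreducible over $\mathbb Q$ of degree $f\ge2$, and let $G$ be an integer polynomial with $1\le\deg G<f$. Let $A(p^e)$ list the values $G(\nu)$ at the roots $\nu$ of $F$ modulo $p^e$. The width is bounded, because the number of roots modulo a prime power is bounded in terms of $F$ (see Nagell [8]). If $vG(\nu)\equiv u\pmod p$ for a root $\nu$, then $p$ divides the resultant of $F$ and $vG-u$. This is a nonzero integer of size $O(N^{2f})$, so it has $O(\ell)$ prime factors. Hence the system is $(N,2)$-irrational for all large $N$.

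We begin by translating irrationality into a property of arrays.

**Lemma 1.** *Take an $(N,B)$-irrational system of width $d$. Form an array whose columns are some of the pairs $(p,a)$, with $p\le N$ and $a$ an entry of $A(p)$. Its rows are pairs $(m,b)$ with $0\le b<m\le N$, where $m$ is divisible by none of the column primes. In row $(m,b)$ and column $(p,a)$ place*
$$(a-b)\,\overline m \bmod p .$$

*(i) Rows belonging to different pairs agree in at most $d\ell^B$ columns.*

*(ii) Choose a row $(m,b)$ and columns $(p_i,a_i)$ with distinct primes, whose product is $r$. Let $t\in[0,r)$ be congruent modulo each $p_i$ to the corresponding entry of the row. Let $c\in[0,mr)$ be congruent to $b$ modulo $m$ and to $a_i$ modulo each $p_i$. Then $|c/(mr)-t/r|<1/r$.*

**Proof.** Rows $(m,b)$ and $(m',b')$ agree in column $(p,a)$ exactly when
$$(m'-m)\,a\equiv bm'-b'm\pmod p.$$
If $m\ne m'$, irrationality allows at most $\ell^B$ such primes. If $m=m'$, then $p$ divides $b-b'\neq0$, which allows at most $\log_2N\le\ell^B$ primes. Each prime belongs to at most $d$ columns, so (i) holds. For (ii), observe that $c=b+mt$. ∎

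For example, the roots of $x^3-2$ give the array
$$\begin{array}{c|ccc}
&(5,3)&(11,7)&(17,8)\\ \hline
(23,16)&4&2&10\\
(29,26)&3&2&7\\
(31,4)&4&4&10
\end{array}$$
The first two entries of the top row determine $t=24$ modulo 55. Thus $16+23\cdot24=568$ is a cube root of 2 modulo $23\cdot5\cdot11=1265$, and $568/1265$ is close to $24/55$.

The next lemma says that the fractions $t/r$ are unbiased in any tall array whose rows seldom agree. We sample $T$ columns from each of $K$ classes. The samples produce $T^K$ different fractions, while the cost of controlling agreements grows only with $KT$.

Three of the ingredients are borrowed. Counting agreements by means of prime divisors comes from Gallagher's larger sieve [2]. High moments of sums of reciprocals were used by Karatsuba [5]. Random substitution in a polynomial is due to Schwartz [9] and Zippel.

**Lemma 2.** *Let $\Lambda$ exceed a suitable absolute constant, and let $K,T$ be positive integers with $(\log\Lambda)^5\le T^K\le\Lambda^2$. Consider a finite array whose columns are divided into classes $\mathcal C_0,\dots,\mathcal C_K$. Each column is labeled with a prime $p\le Y$ and contains residues modulo $p$. Assume the following.*

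*(a) The labels in $\mathcal C_i$ lie in $(P_i,2P_i]$, where $P_i\ge P_0\ge\Lambda^{22}$, and $|\mathcal C_i|\ge P_i/\Lambda$. Different classes have no label in common, and no prime labels more than $\Lambda$ columns.*

*(b) Two independent, uniformly random rows agree in more than $\Lambda$ columns with probability at most $Y^{-2KT}$.*

*Given a row and columns $c_i\in\mathcal C_i$ for $0\le i\le K$, define $r$ and $t$ as in Lemma 1(ii). Then, with all averages uniform,*
$$\mathop{\mathbb E}_{\rm row}\ \mathop{\mathbb E}_{c_0}\ \Bigl|\mathop{\mathbb E}_{c_1,\dots,c_K}e(t/r)\Bigr|\le 2\,T^{-K/4}.\tag{1}$$

**Proof.** Put
$$D=T^K,\qquad \delta=D^{-1/4},\qquad S=KT,\qquad \kappa=\lceil24\log\Lambda/\log D\rceil .$$
For large $\Lambda$ we have
$$\kappa\le\log\Lambda\le D^{1/4},\qquad \Lambda^{24}\le D^\kappa\le\Lambda^{26},\qquad 2K\le\Lambda.\tag{2}$$

A *grid* $\Gamma$ consists of $T$ columns from each of $\mathcal C_1,\dots,\mathcal C_K$. They are chosen uniformly and independently, so repetitions may occur. Let $p_{ij}$ be the label of the $j$th column chosen from $\mathcal C_i$. For $\tau\in\{1,\dots,T\}^K$ put $r_\tau=p_{1\tau_1}\cdots p_{K\tau_K}$.

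Let $c\in\mathcal C_0$ have label $q$. Given any residues $y=(y_{ij}\bmod p_{ij})$ and $z\bmod q$, define $t_\tau$ modulo $qr_\tau$ by
$$t_\tau\equiv z\pmod q,\qquad t_\tau\equiv y_{i\tau_i}\pmod{p_{i\tau_i}}\quad(1\le i\le K),$$
and set
$$H(y,z)=\frac1D\sum_\tau e\Bigl(\frac{t_\tau}{qr_\tau}\Bigr).$$
Call $(y,z)$ *bad* for $(\Gamma,c)$ if $|H(y,z)|>\delta$.

When $y$ and $z$ are read from a fixed row, the average of $H$ over $\Gamma$ is the inner average in (1). Hence the left side of (1) is at most $\delta+\theta$, where $\theta$ is the probability that a random row is bad for a random $(\Gamma,c)$. We shall prove that $\theta\le5/\Lambda$. This suffices, since $\delta\ge\Lambda^{-1/2}$.

*First we show that few residues are bad.* Fix $\Gamma$, $c$, and $y$. By the Chinese remainder theorem,
$$H(y,z)=\frac1D\sum_\tau\gamma_\tau\,e(z\,\overline{r_\tau}/q),$$
where $|\gamma_\tau|=1$ and $\gamma_\tau$ does not depend on $z$. Let $\pi(\Gamma,c)$ be the proportion of tuples $(\tau^1,\dots,\tau^{2\kappa})$ such that
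$$\overline{r_{\tau^1}}+\dots+\overline{r_{\tau^\kappa}}\equiv\overline{r_{\tau^{\kappa+1}}}+\dots+\overline{r_{\tau^{2\kappa}}}\pmod q.\tag{3}$$
By orthogonality, the mean of $|H(y,z)|^{2\kappa}$ over $z$ is at most $\pi(\Gamma,c)$. So for every $y$, the proportion of $z$ for which $(y,z)$ is bad is at most
$$\beta(\Gamma,c)=\delta^{-2\kappa}\,\pi(\Gamma,c).$$

The tuples whose second half is a rearrangement of the first make up a proportion at most $(\kappa/D)^\kappa$. For any other tuple, the difference of the two sides of (3) is a multilinear polynomial of degree $K$ in the variables $\overline{p_{ij}}$. It is nonzero modulo $q$, because its coefficients are integers of absolute value at most $\kappa<q$, not all zero.

For fixed $c$ and random $\Gamma$, these variables are independent. By (a), each takes any given value modulo $q$ with probability at most
$$\frac{\Lambda(P_i/q+1)}{P_i/\Lambda}\le\frac{2\Lambda^2}{P_0}\le2\Lambda^{-20}.$$
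The polynomial therefore vanishes with probability at most $2K\Lambda^{-20}\le\Lambda^{-19}$. This follows by induction on the degree: write it as $xQ_1+Q_0$, where $x$ is one of the variables and $Q_1\ne0$, and note that at most one value of $x$ makes it vanish unless $Q_1$ vanishes. Using (2), we obtain
$$\mathbb E\,\beta\le D^{\kappa/2}\bigl((\kappa/D)^\kappa+\Lambda^{-19}\bigr)\le D^{-\kappa/4}+\Lambda^{13-19}\le2\Lambda^{-6}.\tag{4}$$

*Next we show that the rows cannot concentrate on a small set.* Choose $S$ further columns $c^1,\dots,c^S$ independently and uniformly from $\mathcal C_0$. Together with $\Gamma$ we now have $2S$ samples. Let $\Omega$ be the product of their $2S$ residue rings, with one factor for each sample even if a column is repeated.

For $w\in\Omega$, let $\mu(w)$ be the proportion of rows whose sampled entries equal $w$. Put
$$X=|\Omega|\sum_{w\in\Omega}\mu(w)^2 .$$
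Thus $X$ is $|\Omega|$ times the probability that two random rows agree in all the sampled columns.

We average $X$ over the samples, treating one pair of rows at a time. Since $|\Omega|\le Y^{2S}$, the exceptional pairs in (b) contribute at most 1. For any other pair, the contribution is a product of $2S$ independent factors. Each factor is the label of a sample times the indicator of agreement there, so its mean is at most $2P_i\Lambda/|\mathcal C_i|\le2\Lambda^2$. Therefore
$$\mathbb E\,X\le1+(2\Lambda^2)^{2S}\le(3\Lambda^2)^{2S}.\tag{5}$$

*Finally we combine the two estimates.* Let $\mathcal B\subseteq\Omega$ consist of those $(y,z_1,\dots,z_S)$ for which every $(y,z_s)$ is bad for $(\Gamma,c^s)$. Then $|\mathcal B|\le|\Omega|\prod_s\beta(\Gamma,c^s)$, and Cauchy's inequality gives
$$\mu(\mathcal B)\le X^{1/2}\prod_{s=1}^S\beta(\Gamma,c^s)^{1/2}.$$

Fix $\Gamma$, and let $\theta(\Gamma)$ be the probability that a random row is bad for $(\Gamma,c)$ with $c$ random. Write $\mathbb E'$ for the average over $c^1,\dots,c^S$. Jensen's inequality over the rows, followed by Cauchy's inequality, yields
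$$\theta(\Gamma)^S\le\mathbb E'\mu(\mathcal B)\le(\mathbb E'X)^{1/2}\bigl(\mathbb E_c\,\beta(\Gamma,c)\bigr)^{S/2}.$$
Take $S$th roots and average over $\Gamma$. By Cauchy's inequality, the concavity of $x^{1/S}$, and (4) and (5),
$$\theta\le(\mathbb E\,\beta)^{1/2}(\mathbb E\,X)^{1/(2S)}\le\sqrt2\,\Lambda^{-3}\cdot3\Lambda^2<5/\Lambda.\qquad∎$$

To apply Lemma 2 we must sort the moduli into arrays. We use Mertens's estimate for $\sum1/p$ and the following standard bound [3, Theorem 01]. If $g$ is multiplicative and its values at prime powers lie in $[0,C_0]$, then
$$\sum_{n\le N}g(n)\ll_{C_0}\frac N\ell\exp\Bigl(\sum_{p\le N}\frac{g(p)}p\Bigr).\tag{6}$$

**Lemma 3.** *Given $d,B,K,E$, there is a constant $C$ such that the following holds for all large $N$ and all $(N,B)$-irrational systems of width $d$. Let $T$ be a positive integer with $V^6\le T^K\le\ell^E$, and put*
$$Z=\ell^C,\qquad Y=N^{1/(8KT)}.$$
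*Let $\mathcal S$ be either the set of all positive integers or one of the sets $\mathcal S_k$. Let $\mathcal N$ be the set of $n\in\mathcal S$, $n\le N$, that have at least $K+1$ distinct prime factors in $(Z,Y]$. Then*
$$\sum_{n\in\mathcal N}W(n)\ll T^{-K/4}\sum_{n\in\mathcal S,\ n\le N}\rho(n)+\frac N{\ell^2},$$
*with an implied constant depending only on $d,B,K,E$.*

**Proof.** We may assume that $Y>Z$. Put $\eta=\ell^{-d^2-5}$ and $\Lambda=\ell^{C/22}$, where $C$ is so large that
$$\Lambda\ge\max(d\ell^B,\ \eta^{-2},\ \ell^E).$$
Then $Z=\Lambda^{22}$, and $(\log\Lambda)^5\le T^K\le\Lambda^2$ for large $N$.

Cut $(Z,Y]$ into $O(\ell/\eta)$ intervals $I=(P,P']$ with $P'\le(1+\eta)P$. Call $I$ *rich* if $\sum_{p\in I}\rho(p)\ge\eta^2P$, and *poor* otherwise.

Take rich intervals $I_0<\dots<I_K$, where $I_i=(P_i,P_i']$. Their *box* consists of the integers $mp_0\cdots p_K$ such that

- $p_i\in I_i$ for each $i$;
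- $mP_0'\cdots P_K'\le N$;
- $m$ has no prime factor in $(Z,P_K']$;
- $m$ is a product of $k-K-1$ distinct primes, if $\mathcal S=\mathcal S_k$.

The $p_i$ are the $K+1$ smallest prime factors of such an integer that exceed $Z$. So the representation is unique, and the boxes are disjoint subsets of $\mathcal N$.

If $n\in\mathcal N$ has $\rho(n)>0$ and lies in no box, one of three things happens.

1. We have $n>N(1+\eta)^{-K-1}$. There are $O(\eta N)$ such $n$.
2. The number $n$ is divisible by $pp'$, for two possibly equal primes in the same interval. The number of such $n$ is at most $N\sum_I\bigl(\sum_{p\in I}1/p\bigr)^2\ll N(\eta+1/Z)\ell\ll\eta\ell N$.
3. The number $n$ is divisible by a prime $p$ with $\rho(p)>0$ in a poor interval. Each poor interval accounts for at most $\eta^2N$ such $n$, for a total of $O(\eta\ell N)$.

Now $\sum_{n\le N}\rho(n)^2\ll N\ell^{d^2-1}$ by (6). By Cauchy's inequality, these exceptional $n$ contribute $O(N\ell^{-5/2})$ to $\sum|W(n)|$.

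For each box, form the array of Lemma 1. Its rows are the pairs $(m,b)$, where $m$ is as above and $b$ runs through $A(m)$. Its class $\mathcal C_i$ consists of the pairs $(p,a)$, where $p\in I_i$ and $a$ runs through $A(p)$. The terms $e(c/n)$ belonging to the box correspond exactly to the choices of a row and one column from each class.

The arrays with fewer than $N^{3/8}$ rows account for at most $N^{3/8}(dY)^{K+1}\ll N^{5/8}$ terms altogether.

Consider any other array. Condition (a) of Lemma 2 holds because the intervals are rich. A pair $(m,b)$ is repeated at most $\rho(m)$ times, and $\rho(m)\le N^{1/8}$ for large $N$ by the usual divisor bound. Two random rows therefore belong to the same pair with probability at most $N^{-1/4}=Y^{-2KT}$. Together with Lemma 1(i), this gives condition (b).

By Lemma 1(ii), each term $e(c/n)$ is within $2\pi/Z\le T^{-K/4}$ of the corresponding $e(t/r)$. So Lemma 2 bounds the sum over the box by $3T^{-K/4}$ times its number of terms. Summing over the boxes completes the proof. ∎

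Our first consequence concerns all moduli. Hooley's method saves a small power of $\log N$ that depends on the degree. Here the exponent is arbitrarily close to 1 for every degree.

**Theorem 1.** *For every $\varepsilon>0$ and every $(N,B)$-irrational system of width $d$,*
$$\sum_{n\le N}W(n)\ll_{d,B,\varepsilon}N(\log N)^{-1+\varepsilon}.$$

**Proof.** Assume that $\varepsilon<1$. Apply Lemma 3 to all positive integers, with
$$T=\lceil\ell^{\varepsilon/(2d)}\rceil,\qquad K=E=\lceil8d^2/\varepsilon\rceil.$$
Then $T^{K/4}\ge\ell^d$, while $\sum_{n\le N}\rho(n)\ll N\ell^{d-1}$ by (6). So $\mathcal N$ contributes $O(N/\ell)$.

Let $\omega'(n)$ count the distinct prime factors of $n$ in $(Z,Y]$, and put $g(n)=\rho(n)V^{-\omega'(n)}$. If $n\le N$ and $n\notin\mathcal N$, then $|W(n)|\le V^Kg(n)$. Mertens's estimate gives
$$\sum_{p\le N}\frac{g(p)}p\le d\bigl(\log\log Z+\log(8KT)\bigr)+O(1).$$
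By (6), these $n$ contribute $O\bigl(V^{K+d}\,T^dN/\ell\bigr)=O(N\ell^{-1+\varepsilon})$. ∎

The exponent $-1$ cannot be lowered in this generality. For each prime $p\in(N/2,N]$, let $A(p)$ consist of one random integer from $[0,p/10)$, and leave all other lists empty. Then $\sum_{n\le N}W(n)\gg N/\ell$. A given pair $(u,v)$ is matched by $O(1)$ primes on average, and by more than $\ell^2$ primes with probability $o(N^{-3})$. So the system is almost always $(N,2)$-irrational.

Theorem 1 also applies to the cable, where it gives a by-product. Put $\psi(x)=x-\lfloor x\rfloor-\frac12$. Splitting the sum $J(m)=\sum_{ab\le m}a$ at $\sqrt m$ gives
$$J(m)=\frac{\pi^2}{12}m^2-m\sum_{j\le\sqrt m}\frac{\psi(m/j)}j+O(m).$$
Let $0<\varepsilon<1$, let $\exp((\log m)^\varepsilon)\le N\le\frac12\sqrt m$, and let $1\le h\le\log m$. For large $m$, the system whose only entry is $hm\bmod p^e$ is $(N,2/\varepsilon)$-irrational, since $vhm-u$ is nonzero and has $O(\log m)$ prime factors. Theorem 1 and the Erdős–Turán inequality give
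$$\sum_{j\le N}\psi(m/j)\ll N\ell^{-1+\varepsilon}\log\log m.$$
Partial summation, with trivial estimates outside this range, shows that $J(m)=\pi^2m^2/12+O(m(\log m)^{2\varepsilon})$. The corresponding exponent in Walfisz's estimate [11] is $2/3$.

Now we fix the number of prime factors. Lemma 3 needs only two primes in $(Z,Y]$, and almost every product of three primes supplies them.

**Theorem 2.** *For every fixed $k\ge3$ and every $(N,B)$-irrational system of width $d$,*
$$\sum_{n\in\mathcal S_k,\ n\le N}W(n)\ll_{d,B,k}\frac{N\,V(\log V)^{k-2}}{\ell}.$$

**Proof.** We have $\rho(n)\le d^k$ on $\mathcal S_k$, so the moduli $n\le\sqrt N$ are negligible. Write any other $n\in\mathcal S_k$ as $sp$, where $p$ is its largest prime factor. Then $N/s\ge p>N^{1/(2k)}$, so each $s$ allows $O(N/(s\ell))$ choices of $p$. Summing over all products $s$ of $k-1$ primes up to $N$ gives
$$\sum_{n\in\mathcal S_k,\ n\le N}\rho(n)\ll NV^{k-1}/\ell.$$
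Apply Lemma 3 with $K=E=1$ and $T=\lceil V^{4k}\rceil$. The set $\mathcal N$ then contributes $O(N/\ell)$.

If $n\notin\mathcal N$, then $s$ has at most one prime factor in $(Z,Y]$. Moreover,
$$\sum_{p\le Z}\frac1p+\sum_{Y<p\le N}\frac1p\ll\log\log Z+\log(8T)\ll\log V.$$
The sum of $1/s$ over the relevant $s$ is therefore $O(V(\log V)^{k-2})$, and the stated bound follows. ∎

It remains to compare this bound with the number of terms. We treat the powers of a root simultaneously, as in a question of Hrushovski about prime moduli that is discussed in [7].

**Theorem 3.** *Let $F$ be an integer polynomial of degree $f\ge2$, irreducible over $\mathbb Q$, and fix $k\ge3$. Let $n$ run through the products of $k$ distinct primes with $n\le N$, and let $\nu$ run through the roots of $F$ modulo $n$. As $N\to\infty$, the points*
$$\Bigl(\frac\nu n,\ \frac{\nu^2}n,\ \dots,\ \frac{\nu^{f-1}}n\Bigr)$$
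*become equidistributed in $(\mathbb R/\mathbb Z)^{f-1}$. More precisely, for each fixed nonzero integer vector $(h_1,\dots,h_{f-1})$, the average of $e\bigl((h_1\nu+\dots+h_{f-1}\nu^{f-1})/n\bigr)$ over these pairs $(n,\nu)$ is*
$$O\Bigl(\Bigl(\frac{\log\log\log N}{\log\log N}\Bigr)^{k-2}\Bigr).$$

*The same holds if we retain an arbitrary subset of the roots modulo each prime, and use only those $\nu$ that reduce to retained roots, provided that $\gg y/\log y$ roots are retained for the primes up to $y$, for all large $y$.*

**Proof.** Put $G(x)=h_1x+\dots+h_{f-1}x^{f-1}$. Let $A(p)$ list the values of $G$ at the retained roots, and leave the lists for higher prime powers empty. We saw before Lemma 1 that such a system has bounded width and is $(N,2)$-irrational for large $N$. So Theorem 2 bounds the exponential sum by $O(NV(\log V)^{k-2}/\ell)$.

For large $y$ we have
$$\sum_{p\le y}\rho(p)\gg y/\log y.$$
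This is the prime ideal theorem when all roots are retained, and it is our hypothesis otherwise. Partial summation gives $\sum_{p\le y}\rho(p)/p\gg\log\log y$. Hence
$$\sum_s\frac{\rho(s)}s\gg V^{k-1},$$
where $s$ runs through the products of $k-1$ distinct primes up to $N^{1/(3k)}$; the products with a repeated prime would add only $O(V^{k-3})$.

For each such $s$ we have $N/s\ge N^{2/3}$, and so
$$\sum_{\sqrt N<p\le N/s}\rho(p)\gg \frac N{s\ell}.$$
The moduli $sp$ obtained in this way are distinct members of $\mathcal S_k$. Thus there are $\gg NV^{k-1}/\ell$ pairs $(n,\nu)$ in all. Dividing gives the stated average, and Weyl's criterion gives equidistribution. ∎

The argument does not settle the cases $k=1$ and $k=2$. Lemma 2 needs one prime factor to supply the grid and a second to supply the column $c_0$, and the rest of the modulus must supply many rows. The random example after Theorem 1 shows that irrationality alone cannot suffice when $k=1$. We do not know whether it suffices when $k=2$.
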